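# Near-optimal sparsifiers for stochastic packing: integer programs, hypergraphs and weighted matchings

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a stochastic packing problem each item is active with probability at least $p$. We must query a sparse set of items, non-adaptively, so as to keep a $1-\varepsilon$ fraction of the expected optimum. We prove that degree $O(1/p)$ suffices, independently of the size of the instance, for every packing integer program with bounded column sparsity and bounded entries, and for linear matroid $k$-parity. The previous ratios for these problems were $O(1/k)$. We also obtain ratio $1-\varepsilon$ for kidney exchange with cycles of any bounded length, and degree $\mathrm{poly}(1/\varepsilon)/p$ for weighted matching in general graphs. Together with four lower bounds, these results answer the open question of Dughmi, Kalayci and Liu.

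## 1. Introduction

A *packing system* is a finite set $E$ of items with a down-closed family $\mathcal F$ of *feasible* sets that contains all singletons. Items have weights $w_e>0$, and $f(S)$ is the largest weight of a feasible subset of $S$. A random set $R\subseteq E$ is *active*, and $\mathrm{OPT}=\mathbb E f(R)$. In the *independent model*, each item is active independently with a known probability $p_e\ge p$.

A set $Q\subseteq E$ is an *$\varepsilon$-sparsifier* if
$$\mathbb E f(Q\cap R)\ge(1-\varepsilon)\mathrm{OPT}.$$
Following [DKL], its *degree* is the least $d\ge1$ for which $\mathbf 1_Q/d$ lies in the convex hull of the feasible sets. A union of $d$ feasible sets has degree at most $d$. Degree $\Omega(1/p)$ is necessary even when only one item can be chosen [DKP].

### Previous results

- **Knapsacks and matroids.** Dughmi, Kalayci and Liu [DKL] obtained $\varepsilon$-sparsifiers of degree $\mathrm{poly}(1/\varepsilon)/p$ for knapsack and generalized assignment. Dughmi, Kalayci and Patel [DKP] did so for one matroid.
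- **Unweighted graph matching.** After [BDH, ABGR], Behnezhad [Beh] recently obtained degree $O(\varepsilon^{-2}p^{-1}+\varepsilon^{-3})$.
- **Weighted graph matching.** Ratio $1-\varepsilon$ was known with degree at least exponential in $1/p$ [BD]. With degree $O(1/p)$ the best ratio was $0.68$ [DS].
- **Vertex dropouts.** For unweighted graphs whose vertices also fail, [FGH] obtained ratio $2/3$.
- **Hypergraphs, integer programs and matroid intersections.** Blum et al. [B+] introduced stochastic $k$-set packing to model kidney exchange, and obtained ratio about $4/(k^2+2k)$. Maehara and Yamaguchi [MY] obtained about $1/(2(k-1+1/k))$, and about $1/(4k)$ for $k$-column-sparse programs. For $k$ matroids, [DKP] obtained about $1/(k+\frac1{k+1})$.

The open question of [DKL] asks whether general integer programs have $\varepsilon$-sparsifiers whose degree is polynomial in $1/p$, $1/\varepsilon$ and "intrinsic structural parameters", and independent of the numbers of variables and constraints.

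### New results

Throughout, $0<\varepsilon\le1/2$, $\Gamma=\max_e w_e/\min_e w_e$, and $O(\cdot)$ hides absolute constants. We treat two classes of systems.

- A *$(k,\Delta)$-program* has feasible sets $\{x\in\{0,1\}^E:Ax\le b\}$. The entries of $A$ lie in $\{0,1,\dots,\Delta\}$, each column has at most $k$ nonzero entries, and $b$ is arbitrary.
- A *$k$-subspace system* assigns each item a nonzero subspace of dimension at most $k$ in a vector space. A set is feasible if its subspaces form a direct sum. We put $\Delta=1$ in this case. This class contains matchings in hypergraphs with edges of size at most $k$, and intersections of $k$ matroids representable over a common field.

**Theorem 1.** In the independent model, every $(k,\Delta)$-program and every $k$-subspace system has an $\varepsilon$-sparsifier that is a union of at most
$$\frac1p\cdot\min\Big\{(2k\Delta\Gamma/\varepsilon)^{O(k)},\ (2k\Delta/\varepsilon)^{O(k/\varepsilon)}\Big\}$$
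feasible sets.

In the *shared-failure model*, the items are the edges of a hypergraph, each of size at most $k$, and the feasible sets are the matchings. Each vertex survives independently with a known probability at least $p$. An edge is active if all its vertices survive.

**Theorem 2.** In the shared-failure model there is an $\varepsilon$-sparsifier that is a union of at most $(2\Gamma/(\varepsilon p))^{c_k}$ matchings, where $c_k=(2k)^{O(k)}$. Here $\Gamma$ may be replaced by $(2k/\varepsilon)^{1/\varepsilon}$.

For kidney exchange with cycles of length at most $L$, let the vertices be the patient–donor pairs and the arcs between them, and let the edges be the cycles. Then $k=2L$. So for fixed $L$, $\mathrm{poly}(1/(\varepsilon p))$ non-adaptive compatibility tests per pair preserve a $1-\varepsilon$ fraction of the expected number of transplants, even if pairs also drop out.

**Theorem 3.** In the independent model, matching in a simple graph with arbitrary weights has an $\varepsilon$-sparsifier of maximum degree $\varepsilon^{-O(1)}/p$. If vertices also survive independently with probability at least $p$, maximum degree $(\varepsilon p)^{-O(1)}$ suffices. A randomized algorithm achieves these bounds, with the expectation also taken over its coins, in time polynomial in the input size, $1/\varepsilon$ and $1/p$.

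**Theorem 4.** The following lower bounds on the degree of $\varepsilon$-sparsifiers hold in the independent model.

- **(a)** For $p=1/2$, some absolute $\varepsilon>0$ and arbitrarily large $\Delta$, there are unweighted $(7,\Delta)$-programs that need degree $\Delta^{\Omega(1)}$.
- **(b)** For every integer $m\ge2$ and every $p$, there is an unweighted program with two constraints that needs degree $p^{-m}/3$ when $\varepsilon=1/(3m)$.
- **(c)** For large $k$, unweighted $k$-set packing can need degree $2^{\Omega(k)}/p$ when $\varepsilon=1/4$.
- **(d)** For arbitrarily small $\varepsilon$, weighted $3$-set packing with $p=1/2$ can need degree $2^{\Omega(\varepsilon^{-1/5})}$.

Thus the question of [DKL] has a positive answer for every fixed column sparsity, with degree linear in $1/p$ and polynomial in $1/\varepsilon$, $\Delta$ and $\Gamma$. The answer becomes negative if either $\Delta$ or $\Gamma$ is omitted, or if polynomial dependence on $k$ is required.

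Theorems 1 and 2 bound the number of queries. We do not claim that their sparsifiers can be found in polynomial time. We have not optimized exponents, and for unweighted graphs the bound of [Beh] is sharper.

### Method

Take the optimum of a random realization and reveal a few of its items. Given these, small random blocks of the remaining optimum are close in relative entropy to independent samples from one distribution $\mu$.

We keep the items that are likely under $\mu$ and subsample the others, as in the crucial/non-crucial split of [BFHR]. A counting argument shows that each block can be almost entirely replaced from the subsample, whatever the rest of the solution is. The revealed items say little about $R$, so the resulting query set also works for a fresh realization. This shrinks an instance of density $D$ to one of density $\mathrm{polylog}\,D$, and we iterate.

The conditioning step is a form of the pinning lemma [Mon, RT]. The counting step combines the two-families theorem [Bol, Lov] with the planting arguments used for spread measures [ALWZ, FKNP, PP].

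## 2. Tools

Logarithms are natural. For a random variable $Y$ and a distribution $P$, $\mathrm{KL}(Y\|P)$ is the relative entropy of the law of $Y$ with respect to $P$. We use the chain rule, data processing, and the standard inequality
$$\mathbb E\,h(Y)\le \mathrm{KL}(Y\|P)+\ln\mathbb E_P\exp(h).\tag{1}$$

### 2.1 Ladders

Two sets are *compatible* if they are disjoint and their union is feasible. For integers $1\le t\le r$, an *$(r,t)$-ladder* is a sequence of compatible pairs $(T_i,C_i)$ such that $|T_i|=t$, $|C_i|\le r-t$, and $T_i$ is not compatible with $C_j$ whenever $i<j$.

Let $\kappa\ge1$ be an integer and let $\alpha\ge1$. A system is *$(\kappa,\alpha)$-tame* if every $(r,t)$-ladder has length at most $(\alpha r/t)^{\kappa t}$.

**Lemma 5.** Every $k$-subspace system is $(k,3)$-tame. Every $(k,\Delta)$-program is $(k+1,6\Delta)$-tame.

*Proof.* We use the skew two-families theorem for subspaces [Lov, Für]. It states that a sequence of pairs of subspaces with $\dim U_i\le a$, $\dim U'_i\le a'$, $U_i\cap U'_i=0$, and $U_i\cap U'_j\ne0$ for $i<j$, has length at most $\binom{a+a'}a$. Applied to the spans of $T_i$ and $C_i$, it bounds the length of a ladder by $\binom{kr}{kt}\le(3r/t)^{kt}$.

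For a program, add the rows $x_e\le1$ and put $\kappa=k+1$. Now $T$ and $C$ are compatible exactly when $A\mathbf 1_T+A\mathbf 1_C\le b$.

Let $\rho=t/(r+t)$. Independently for each row $h$, choose $j\ge0$ with probability $(1-\rho)\rho^j$, and let $G_h$ be a sum of $j$ independent uniform elements of $\{1,\dots,\Delta\}$. Let $\mathcal E_i$ be the event that $G_h=(A\mathbf 1_{T_i})_h$ for every row $h$ used by $T_i\cup C_i$.

A row used by exactly $j$ items of $T_i$ has the required value with probability at least $(1-\rho)(\rho/\Delta)^j$. Hence
$$\Pr[\mathcal E_i]\ge(1-\rho)^{\kappa r}(\rho/\Delta)^{\kappa t}\ge\big(t/(6\Delta r)\big)^{\kappa t}.$$
On $\mathcal E_i$ we have, coordinatewise,
$$A\mathbf 1_{T_i}\le\min(G,b)\le b-A\mathbf 1_{C_i}.$$
If $\mathcal E_i$ and $\mathcal E_j$ both held with $i<j$, then $T_i$ would be compatible with $C_j$. So the events are disjoint, and the bound follows. ∎

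### 2.2 Replacement

The next lemma is the main step. It allows arbitrary dependence between the blocks.

**Lemma 6.** Consider a $(\kappa,\alpha)$-tame system with weights in $[0,1]$. Let $N\subseteq E$, let $K>0$, and let $\mu$ be a distribution on a finite alphabet containing $N$. Suppose that:

- $L$ is a random feasible set with $|L|\le r$.
- $P_1,\dots,P_m$ are random sequences over the alphabet, of fixed lengths $s_i\le r$, and each item of $L\cap N$ occurs in one of them.
- $W\subseteq N$ is independent of $(L,P_1,\dots,P_m)$ and has independent coordinates, with $\Pr[e\in W]\ge Kr\mu(e)\Pr[e\notin W]$ for all $e\in N$.

Then there is a random feasible set $L'$ with $L\setminus N\subseteq L'\subseteq(L\setminus N)\cup W$ and $|L'|\le|L|$, such that
$$\mathbb E[w(L)-w(L')]\le\sum_{i=1}^m\mathrm{KL}(P_i\|\mu^{\otimes s_i})+m\kappa\alpha(3/K)^{1/\kappa}r .$$

*Proof.* Number the items. Order sets by weight, breaking ties by $\sum_{e\in S}2^{-e}$. Adding the same disjoint set to two sets preserves their order.

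Call a nonempty $T\subseteq X$ a *best response in $X$* if, for some $C$ with $|C|\le r-|T|$, it is the best $|T|$-element subset of $X$ compatible with $C$. List the $t$-element best responses in $X$ from best to worst, each with its set $C$. This list is an $(r,t)$-ladder. So, with $a=\alpha(3/K)^{1/\kappa}r$,
$$1+\sum_{T\text{ best response in }X}(3/K)^{|T|}\le1+\sum_{t\ge1}(a/t)^{\kappa t}\le1+\sum_{t\ge1}\frac{(\kappa a)^{\kappa t}}{(\kappa t)!}\le\exp(\kappa a).\tag2$$

For a sequence $P$, let $h(P,W)$ be the largest size of a set $T\subseteq N\setminus W$ whose items all occur in $P$ and which is a best response in $W\cup T$. Put $h=0$ if there is no such set.

Suppose first that $P\sim\mu^{\otimes s}$ with $s\le r$, independently of $W$. All items of $T$ occur in $P$ with probability at most $\prod_{e\in T}r\mu(e)$. For disjoint $Y,T\subseteq N$, the hypothesis on $W$ gives
$$\Pr[W=Y]\prod_{e\in T}r\mu(e)\le K^{-|T|}\Pr[W=Y\cup T].$$
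Summing over $Y$ and $T$, and then using (2),
$$\mathbb E\exp h(P,W)\le1+\sum_T(3/K)^{|T|}\Pr[T\text{ is a best response in }W]\le\exp(\kappa a).$$
By (1), the actual blocks therefore satisfy
$$\mathbb E\,h(P_i,W)\le\mathrm{KL}(P_i\|\mu^{\otimes s_i})+\kappa a.\tag3$$

Now start from $L$ and process the blocks in turn. At step $i$, let $S$ consist of the current items that lie in $N\setminus W$ and occur in $P_i$. Let $C$ consist of the other current items. Let $S'$ be the best $|S|$-element subset of $S\cup W$ compatible with $C$, so $w(S')\ge w(S)$. Replace the current set by $C\cup(S'\cap W)$.

This loses weight at most $|T|$, where $T=S'\setminus W\subseteq S$. If $T$ is nonempty, it is the best $|T|$-element subset of $W\cup T$ compatible with $C\cup(S'\cap W)$, since a better one would improve $S'$. Hence $|T|\le h(P_i,W)$.

Each step removes only items of $N\setminus W$, adds only items of $W$, and does not increase the size. After the last step no item of $N\setminus W$ remains. Summing (3) completes the proof. ∎

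### 2.3 Pinning

**Lemma 7.** Let $X=(X_1,\dots,X_r)$ be an exchangeable sequence over a finite alphabet. Suppose $\mathrm{KL}(X\|\pi^{\otimes r})\le\ell r$ for some distribution $\pi$ and some $\ell\ge1$. Let $0<\delta\le1/2$.

Then there are an index $j\le\delta^2r/\ell$ and a division of $X_{j+1},\dots,X_r$ into $m\le8\ell^2/\delta^3$ blocks $P_i$, of fixed lengths $s_i$, such that
$$\mathbb E_\sigma\sum_i\mathrm{KL}\big((P_i\mid\sigma)\,\big\|\,\mu^{\otimes s_i}\big)\le2\delta r.$$
Here $\sigma=(X_1,\dots,X_j)$, and $\mu$ is the law of $X_{j+1}$ given $\sigma$.

*Proof.* By exchangeability, the entropies $h_i=H(X_{i+1}\mid X_1,\dots,X_i)$ are nonincreasing. The numbers $d_i=\mathbb E\ln(1/\pi(X_1))-h_i$ are therefore nondecreasing. They are conditional relative entropies, so they are nonnegative, and they sum to at most $\ell r$. Thus $d_i\le2\ell$ for $i\le r/2$.

Put $a=\lceil\ell/\delta\rceil$ and $x=\delta^2r/(\ell a)$. If $x<1$, take $j=0$ and blocks of length $s=1$. All the divergences then vanish.

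Otherwise let $s=\lfloor x\rfloor$. Since $as\le\delta^2r/\ell\le r/2$, some $j\in\{0,s,\dots,(a-1)s\}$ satisfies $h_j-h_{j+s}\le2\ell/a\le2\delta$. Use blocks of length $s$, except for a possibly shorter last block. By exchangeability, a block of length $s'\le s$ has expected divergence
$$\sum_{i<s'}(h_j-h_{j+i})\le2\delta s'.$$

In both cases $s\ge x/2$, so $m\le\lceil r/s\rceil\le4r/x\le8\ell^2/\delta^3$. ∎

### 2.4 Removing a conditioning

The following is a case of Marton's transportation inequality [Mar].

**Lemma 8.** Let $P$ be a product distribution on the subsets of a finite set, and let $g$ be a set function. Suppose every $Y$ has a subset $I(Y)$ of size at most $v$ such that $g(X)\ge g(Y)-|I(Y)\setminus X|$ for all $X$. Then every random set $Y$ satisfies
$$\mathbb E g(Y)\le\mathbb E_Pg+\sqrt{2v\,\mathrm{KL}(Y\|P)}.$$

*Proof.* Let $p_i$ be the marginals of $P$. Let $q_i$ be the probability that $i\in Y$ given the earlier coordinates of $Y$.

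Given $Y$, form $X$ by independently deleting each $i\in Y$ with probability $(q_i-p_i)_+/q_i$ and adding each $i\notin Y$ with probability $(p_i-q_i)_+/(1-q_i)$. Given the earlier coordinates of both sets, $i\in X$ with probability $p_i$. So $X\sim P$. By Cauchy–Schwarz,
$$\mathbb E|I(Y)\setminus X|\le\Big(v\,\mathbb E\sum_{i\in Y}\frac{(q_i-p_i)_+^2}{q_i^2}\Big)^{1/2}=\Big(v\,\mathbb E\sum_i\frac{(q_i-p_i)_+^2}{q_i}\Big)^{1/2}.$$
For $q\ge p$, the relative entropy of Bernoulli$(q)$ with respect to Bernoulli$(p)$ is at least $(q-p)^2/(2q)$. The chain rule finishes the proof. ∎

### 2.5 Iteration

**Lemma 9.** Consider a collection of objects, each with a finite size and a value. Let $B,c\ge1$ and $r>0$. Suppose that for all $D\ge1$ and $0<\delta\le1/2$, every object of size at most $Dr$ can be replaced by one of size at most $(B\ln(4D)/\delta)^c\,r$, losing value at most $B\delta r$.

Then for $0<\eta\le1$, every object can be replaced by one of size at most $D_0r$, where $D_0=(24B^2c^2/\eta)^{2c}$, losing value at most $\eta r$.

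*Proof.* For $D\ge D_0$ take $\delta=8BcD^{-1/(2c)}\le1/3$. Since $\ln(4D)\le2c(4D)^{1/(2c)}$, the new size is at most $Dr/2$. Apply this for $D=2^iD_0$, with $i$ decreasing from a large enough value to $1$. The total loss is at most
$$\frac{\eta r}{3c}\sum_{i\ge1}2^{-i/(2c)}\le\eta r.\qquad∎$$

## 3. Independent items

In this section and the next, weights are at most $1$, $r\ge1$ is an integer, and $0<\eta\le1$. Let $f_r(S)$ be the largest weight of a feasible subset of $S$ with at most $r$ items.

**Proposition 10.** For a $(\kappa,\alpha)$-tame system in the independent model, there is a random set $Q$, independent of $R$, with
$$\mathbb E|Q|\le(2\kappa\alpha/\eta)^{O(\kappa)}\,r/p\qquad\text{and}\qquad\mathbb Ef_r(Q\cap R)\ge\mathbb Ef_r(R)-\eta r.$$

*Proof.* The objects are the vectors $y$ with $0\le y_e\le p_e$. Let $\mathsf P_y$ be the product distribution with marginals $y$. The size of $y$ is $\sum_ey_e$, and its value is $F(y)=\mathbb E_{\mathsf P_y}f_r$.

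If each $e$ is put in $Q$ independently with probability $y_e/p_e$, then $Q\cap R\sim\mathsf P_y$ and $\mathbb E|Q|\le\sum_ey_e/p$. So it suffices to verify the hypothesis of Lemma 9 with $B=6\kappa\alpha$ and $c=4\kappa$.

Let $y$ have size at most $Dr$, and put $\ell=\ln(4D)$. Draw $Y\sim\mathsf P_y$, and let $M\subseteq Y$ attain $f_r(Y)$. Pad $M$ to length $r$ with copies of a symbol $\bot$, and list it in uniformly random order as $X_1,\dots,X_r$.

*Step 1: entropy bounds.* For any $j\le r$, let $\sigma=(X_1,\dots,X_j)$ and let $J$ be its set of items. Obtain $Y^\circ$ from $Y$ by resampling the coordinates in $J$ according to $\mathsf P_y$. Put $u(e)=3y_e/r$ and $u(\bot)=1$. The total mass of $u$ is at most $4D$. Let $\pi$ be $u$ normalized.

Fix a possible value $x$ of $\sigma$, containing $a$ items. Given $Y$, the probability that $\sigma=x$ is at most
$$\frac{\mathbf 1[J\subseteq Y]}{r(r-1)\cdots(r-a+1)}\le(3/r)^a\,\mathbf 1[J\subseteq Y].$$
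For this fixed $J$, the event $J\subseteq Y$ is independent of the resampled set. So for every $S$,
$$\Pr[\sigma=x,\ Y^\circ=S]\le\mathsf P_y(S)\prod_{i\le j}u(x_i)\le\exp(j\ell)\,\pi^{\otimes j}(x)\,\mathsf P_y(S).$$
Taking $j=r$ gives $\mathrm{KL}(X\|\pi^{\otimes r})\le\ell r$. From now on let $j$, $\mu$ and the $m$ blocks be those of Lemma 7. The last display and the chain rule give
$$\mathbb E_\sigma\,\mathrm{KL}\big((Y^\circ\mid\sigma)\,\|\,\mathsf P_y\big)\le j\ell\le\delta^2r.\tag4$$

*Step 2: the new vector.* Put $K=3(8\kappa\alpha\ell^2/\delta^4)^\kappa$, which is at most $(B\ell/\delta)^c$. Given $\sigma$, define
$$y'_e=\min\{y_e,Kr\mu(e)\},\qquad N=\{e:Kr\mu(e)<y_e\}.$$
The size of $y'$ is at most $Kr$. Using fresh randomness, let $W$ contain each $e\in N$ independently with probability $y'_e$.

Apply Lemma 6, conditionally on $\sigma$, to $L=M\setminus J$. The resulting set lies in $(Y^\circ\setminus N)\cup W$. Discarding $J$ costs at most $\delta r$. The divergence terms cost at most $2\delta r$ in expectation. The last term in Lemma 6 is at most $\delta r$ by the choice of $K$. Thus
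$$\mathbb Ef_r\big((Y^\circ\setminus N)\cup W\big)\ge F(y)-4\delta r.$$

*Step 3: a fresh realization.* For fixed $\sigma$ and $W$, the function $g(S)=f_r((S\setminus N)\cup W)$ satisfies Lemma 8 with $v=r$. Indeed, we can take $I(S)$ to be the part of an optimal solution outside $N$.

If $S\sim\mathsf P_y$ is independent of everything else, then given $\sigma$ the set $(S\setminus N)\cup W$ has law $\mathsf P_{y'}$. By Lemma 8, (4) and Jensen's inequality,
$$\mathbb E_\sigma F(y')\ge F(y)-4\delta r-\sqrt2\,\delta r\ge F(y)-B\delta r.$$
Some value of $\sigma$ therefore gives the required $y'$. ∎

## 4. Shared failures

**Proposition 11.** In the shared-failure model there is a set $Q$ with
$$|Q|\le(2/(\eta p))^{(2k)^{O(k)}}\,r\qquad\text{and}\qquad\mathbb Ef_r(Q\cap R)\ge\mathbb Ef_r(R)-\eta r.$$

*Proof.* Now the objects are sets $Q$ of edges, with size $|Q|$ and value $F(Q)=\mathbb Ef_r(Q\cap R)$. We verify the hypothesis of Lemma 9 with $B=12k/p$ and $c=4(2k+6)^{k+1}$.

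Let $|Q|\le Dr$ and $\ell=\ln(4D)$. Let $U\sim\mathsf P$ be the set of surviving vertices, and let $M$ attain $f_r(Q\cap R)$. Form $X$ from $M$ as before.

Put $u(e)=3/r$ for $e\in Q$ and $u(\bot)=1$, and let $\pi$ be $u$ normalized. As in Step 1, a prefix $\sigma$ of length $j$ satisfies $\Pr[\sigma=x\mid U]\le\exp(j\ell)\pi^{\otimes j}(x)$. So Lemma 7 applies, and for its prefix $\sigma$,
$$\mathbb E_\sigma\,\mathrm{KL}\big((U\mid\sigma)\,\|\,\mathsf P\big)\le\delta^2r.\tag5$$
Let $L$ be $M$ without the edges in $\sigma$. The construction below is conditional on $\sigma$.

*Levels.* Define the integers
$$a=\lceil96k^2\ell^2/(\delta^4p)\rceil,\qquad H_0=1,\qquad K_i=(aH_i)^{k+2},\qquad H_{i+1}=aK_i^2.$$
Put $x(v)=r\mu(\{e:v\in e\})$ and $V_i=\{v:x(v)\ge1/H_i\}$. Then $|V_i|\le kH_ir$. Also $v$ is covered by $L$ with probability at most $x(v)$.

An edge $e$ has at most $k$ vertices, so it misses $V_{i+1}\setminus V_i$ for some $i\in\{0,\dots,k\}$. The least such $i$ is its *level*. Its *core* is $e\cap V_i$ and its *fringe* is $e\setminus V_i$. Every fringe vertex has $x(v)<1/H_{i+1}$.

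*Sampling.* Independently for each edge $e\in Q$, create a Poisson number of copies with mean $K_ir\mu(e)$, where $i$ is the level of $e$. Let $Q'$ be the set of edges that have a copy. Then $\mathbb E|Q'|\le K_kr$.

Each copy draws its own independent survival outcomes for its fringe vertices, and is *good* if they all survive. Let $W_i$ be the set of level-$i$ edges that have a good copy. The number of good copies of $e$ is Poisson with some mean $\lambda\ge p^kK_ir\mu(e)$. Hence
$$\Pr[e\in W_i]/\Pr[e\notin W_i]=\exp(\lambda)-1\ge p^kK_ir\mu(e).$$

*Replacing one level.* Form an auxiliary hypergraph. Each level-$i$ edge becomes its core together with one private vertex, and keeps its weight. Each $v\in V_i$ gives a singleton edge of weight zero. By Lemma 5 this system is $(k+1,3)$-tame.

Take the level-$i$ edges of $L$, and add the singletons of all vertices of $V_i$ that they do not cover. This is an auxiliary matching of size at most $r_i=2kH_ir$. Apply Lemma 6 to it with size bound $r_i$, with $N$ the set of level-$i$ edges, with $W=W_i$, and with
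$$K=\frac{p^kK_i}{2kH_i}\ge3(paH_i)^{k+1}\ge3\,(12k^2mH_i/\delta)^{k+1}.$$
The last term in Lemma 6 is then at most $\delta r$. So the expected loss, averaged over $\sigma$, is at most $3\delta r$. The singletons stay in the matching, so the new cores use only vertices of the old level-$i$ cores.

Do this for every level, and choose a good copy of each selected edge. At most $r$ copies are chosen. Their cores are pairwise disjoint and are covered by $L$. Their expected weight is at least $F(Q)-(3k+4)\delta r$.

*Collisions.* A *collision* is a triple $(\gamma,v,\gamma')$ in which $\gamma$ is a copy, $v$ is a fringe vertex of $\gamma$, and $\gamma'\ni v$ is either an edge of $L$ or another copy of level at most that of $\gamma$. Writing $i(e)$ for the level of $e$, the expected number of collisions is at most
$$\sum_eK_{i(e)}r\mu(e)\cdot k\cdot\frac{1+K_{i(e)}}{H_{i(e)+1}}\le\frac{2kr}a\le\delta r.$$
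For each collision, discard $\gamma$ from the chosen copies. If $\gamma'$ is a copy, discard it too. Otherwise discard the chosen copy, if any, whose core contains $v$. The expected cost is at most $2\delta r$.

Define $U^*$ from $U$ as follows. Each vertex in the fringe of some copy takes the outcome drawn by the first such copy, in a fixed order. Other vertices keep their outcomes.

Consider a remaining chosen copy. Its fringe vertices lie in no other fringe and are not covered by $L$. Its core vertices lie in $U$ and in no fringe. So the remaining copies form a matching in $Q'$ all of whose vertices lie in $U^*$.

*A fresh realization.* Given $\sigma$, the numbers of copies are independent of $U$. Given these numbers too, $U^*$ is obtained from $U$ by resampling a fixed set of coordinates. This does not increase relative entropy with respect to $\mathsf P$.

Apply Lemma 8 to the optimal weight of a matching of at most $r$ edges of $Q'$ inside a vertex set. Here $I(\cdot)$ is the vertex set of that matching, and $v=kr$. With (5), this gives
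$$\mathbb EF(Q')\ge F(Q)-(3k+6+\sqrt{2k})\delta r.$$
Replace $Q'$ by the empty set when $|Q'|>K_kr/\delta$. By Markov's inequality this costs at most $\delta r$. Some outcome now loses at most $12k\delta r$.

Finally, $aH_{i+1}\le(aH_i)^{2k+6}$ and $a\le(B\ell/\delta)^4$. So $K_k/\delta\le a^{(2k+6)^{k+1}}\le(B\ell/\delta)^c$, as required. ∎

## 5. Proofs of Theorems 1 and 2

Call a random set $Q$, independent of $R$, *$(\varepsilon,\lambda)$-good* if
$$\mathbb Ef(Q\cap R)\ge(1-\varepsilon)\mathrm{OPT}\qquad\text{and}\qquad\mathbb Ew(Q)\le\lambda\,\mathrm{OPT}.$$

### 5.1 From total weight to degree

Given such a $Q$, put $d=\lceil\lambda/\varepsilon\rceil$. Remove a maximum-weight feasible subset from $Q$, and repeat until $d$ sets have been removed. Let $Q'$ be their union.

Each removed set weighs at least $f(Q\setminus Q')$, so $f(Q\setminus Q')\le w(Q)/d$. Since $f$ is monotone and subadditive,
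$$f(Q'\cap R)\ge f(Q\cap R)-w(Q)/d.$$
Some outcome of $Q'$ is therefore a $2\varepsilon$-sparsifier that is a union of $d$ feasible sets. It remains to find good sets and rescale $\varepsilon$.

### 5.2 Bounds in terms of $\Gamma$

Scale the weights into $[1/\Gamma,1]$. Let $\nu$ be the largest size of a feasible subset of $R$, and let $n=\mathbb E\nu\le\Gamma\,\mathrm{OPT}$.

In both models, $\nu\ge r+t$ implies that the increasing events $\nu\ge r$ and $\nu\ge t$ occur on disjoint sets of independent coordinates. The van den Berg–Kesten inequality [BK] gives $\Pr[\nu\ge r+t]\le\Pr[\nu\ge r]\Pr[\nu\ge t]$. Summing over $t\ge1$,
$$\mathbb E[f(R)-f_r(R)]\le\mathbb E(\nu-r)_+\le n^2/r.$$

Apply Proposition 10 or 11 with $r=\lceil2\Gamma n/\varepsilon\rceil$ and $\eta=\varepsilon n/(2\Gamma r)$. Both $n^2/r$ and $\eta r$ are at most $\varepsilon\,\mathrm{OPT}/2$. Moreover,
$$r\le\frac{\mathrm{OPT}}\eta,\qquad\frac1\eta\le\frac{2\Gamma}\varepsilon\Big(\frac{2\Gamma}\varepsilon+\frac1n\Big).$$

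In the shared-failure model $n\ge p^k$. We obtain a good set with $\lambda=(2\Gamma/(\varepsilon p))^{(2k)^{O(k)}}$.

In the independent model with $n\ge1/2$, Lemma 5 gives $\lambda=(2k\Delta\Gamma/\varepsilon)^{O(k)}/p$. If $n<1/2$, put $s=\sum_ep_e$. From $n\ge1-\exp(-s)$ we get $s\le2n$. Then $w(E)\le s/p\le2\Gamma\,\mathrm{OPT}/p$, so $Q=E$ is good.

### 5.3 Arbitrary weights

We use weight shifting as in [GP]. Put $q=k\Delta$. Our systems have the following exchange property: if $S_0$ and $S$ are disjoint feasible sets, then deleting at most $q|S_0|$ items from $S$ makes it compatible with $S_0$.

- For a program, take $b$ integral. The total overload of $S_0\cup S$ is at most $q|S_0|$. Deleting an item of $S$ that uses an overloaded row lowers it by at least one.
- For subspaces, and hence for hypergraph matchings, take a maximal $S'\subseteq S$ compatible with $S_0$. Each $e\in S\setminus S'$ gives a vector in the span of $S_0$ that equals a nonzero vector of $e$'s subspace modulo the span of $S'$. These vectors are independent, so there are at most $k|S_0|$ of them.

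For $\beta>1+q$, define the weight classes $E_i=\{e:\beta^{-i-1}<w_e\le\beta^{-i}\}$. Suppose $S_1,S_2,\dots$ lie in successive intervals of classes, heaviest first, with at least one class between any two intervals. Then
$$f\Big(\bigcup_gS_g\Big)\ge\Big(1-\frac q{\beta-1}\Big)\sum_gf(S_g).\tag6$$
To see this, merge the optimal solutions from heaviest to lightest using the exchange property. An item of weight $w$ from $S_g$ is charged at most $q\beta^{-h}w$ for deletions from $S_{g+h}$. Sum over $h\ge1$.

Take $\beta=1+q/\varepsilon$. Delete the classes in the residue modulo $\lceil1/\varepsilon\rceil$ that contributes least to the expected optimum. The other classes form separated intervals, each with weight ratio $(2q/\varepsilon)^{O(1/\varepsilon)}$.

By subadditivity and (6), the expected optima of these intervals sum to between $(1-\varepsilon)\mathrm{OPT}$ and $2\,\mathrm{OPT}$. Take an $(\varepsilon,\lambda)$-good set for each interval from Section 5.2. By (6), their union is $(3\varepsilon,2\lambda)$-good. This proves Theorems 1 and 2. ∎

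## 6. Weighted graphs: proof of Theorem 3

Vertex and edge failures together are an instance of the shared-failure model with $k=3$, obtained by giving each edge a private third vertex. So we can treat both cases at once.

### 6.1 Existence

Use the classes $E_i$ with $\beta=6/\varepsilon^2$, and put $G_i=E_{i-1}\cup E_i\cup E_{i+1}$. We need an additive variant of the matching composition lemma of Bernstein et al. [BCDLST].

**Lemma 12.** For edge sets $H\subseteq R$, put $D_i=f(G_i\cap R)-f(G_i\cap H)$. Then
$$f(H)\ge(1-2\varepsilon)f(R)-\varepsilon^{-1}\sum_iD_i.$$

*Proof.* Let the matching $M\subseteq R$ maximize $w(M)-\varepsilon w(M\setminus H)$. Then $w(M)\ge(1-\varepsilon)f(R)$.

Fix $i$. Let $B_i=(M\cap E_i)\setminus H$, and let $N$ be an optimal matching of $G_i\cap H$. Call an edge of $M$ *heavy* if its class is at most $i-2$, and *light* if its class is at least $i+2$.

The set $(M\cap G_i)\triangle N$ consists of alternating paths and cycles, and it contains $B_i$. Heavy and light edges meet it only at ends of paths. From each end covered by a heavy edge, walk to the first edge of $B_i$, if there is one. Let $Z_i$ be the set of edges found. Each heavy edge accounts for at most two of them.

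Let $U$ be the union of those components of $((M\cap G_i)\setminus Z_i)\triangle N$ that contain an edge of $B_i$. No heavy edge meets $U$. Since $N\triangle U$ is a matching of $G_i\cap R$, we have $w(U\setminus N)-w(U\cap N)\le D_i$.

Form $(M\setminus Z_i)\triangle U$ and delete the light edges that meet $U$. There are at most two per component, so they weigh at most $2w(B_i)/\beta$ in total. The result is a matching that avoids $B_i$ and whose new edges all lie in $H$. The choice of $M$ implies
$$\varepsilon w(B_i)\le D_i+\beta^{-i}|Z_i|+2w(B_i)/\beta.$$

An edge $e\in M$ of class $j$ contributes at most $2\sum_{i\ge j+2}\beta^{-i}\le4w_e/\beta$ to $\sum_i\beta^{-i}|Z_i|$. Summing over $i$ gives
$$\varepsilon w(M\setminus H)\le\sum_iD_i+\varepsilon^2w(M).$$
Now use $f(H)\ge w(M)-w(M\setminus H)$. ∎

Each $G_i$ has weight ratio at most $\beta^3$. By Section 5.2 it has an $(\varepsilon^2,\lambda)$-good set $Q_i$, with $\lambda=\varepsilon^{-O(1)}/p$ in the first case and $\lambda=(\varepsilon p)^{-O(1)}$ in the second.

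Applying (6) with $q=2$ to each residue of $i$ modulo $4$ gives $\sum_if(G_i\cap R)\le8f(R)$. Let $Q=\bigcup_iQ_i$. By Lemma 12 with $H=Q\cap R$, the set $Q$ is $(10\varepsilon,8\lambda)$-good. After rescaling $\varepsilon$, Section 5.1 gives an $\varepsilon$-sparsifier of the claimed maximum degree. Call this degree bound $d$.

### 6.2 The algorithm

Let $\mathcal Z$ be the set of $z\in[0,1]^E$ with $\sum_{e\ni v}z_e\le d$ for every vertex $v$. Let $\phi(z,R)$ be the maximum of $w\cdot x$ over points $x\le z$ of the matching polytope of $R$. By Section 6.1, some $z\in\mathcal Z$ has $\mathbb E\phi(z,R)\ge(1-\varepsilon)\mathrm{OPT}$.

Scale so that $\max_ew_e=1$. Then $\mathrm{OPT}\ge p^3$, $0\le\phi\le|E|$, and $\phi$ is $1$-Lipschitz in $z$ for the $\ell_1$ norm. By Hoeffding's inequality and a union bound over a grid, $\mathrm{poly}(|E|,1/\varepsilon,1/p)$ simulated realizations estimate $\mathbb E\phi(z,R)$ within $\varepsilon\,\mathrm{OPT}$ for all $z$ at once, with probability $1-\varepsilon$.

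Maximizing the sample average over $\mathcal Z$ is a linear program with polynomial-time separation [Edm, GLS]. So with probability $1-\varepsilon$ we find $z\in\mathcal Z$ with $\mathbb E\phi(z,R)\ge(1-3\varepsilon)\mathrm{OPT}$.

Sample each edge independently with probability $q_e=\min\{1,z_e/\varepsilon^3\}$. Delete all edges at vertices of sampled degree greater than $1+d/\varepsilon^4$. Output the remaining set $Q$.

To analyze this, fix $R$ and a point $x$ attaining $\phi(z,R)$. Give each sampled edge the value $x'_e=x_e/q_e$. This equals $x_e$ if $q_e=1$, and is at most $\varepsilon^3$ otherwise.

Condition on $e$ being sampled. The $x'$-load of an endpoint of $e$ has mean at most $1+\varepsilon^3$ and variance at most $\varepsilon^3$. By Chebyshev's inequality it exceeds $1+2\varepsilon$ with probability at most $\varepsilon$. By Markov's inequality, the endpoint exceeds the degree limit with probability at most $\varepsilon$. Set $x'$ to zero on all edges at vertices of either kind. The resulting vector $x''$ is supported on $Q\cap R$, and $\mathbb E\,w\cdot x''\ge(1-4\varepsilon)\,w\cdot x$.

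We check that $(1-3\varepsilon)x''$ satisfies Edmonds' constraints. Its vertex loads are at most $1-\varepsilon$, which also gives the constraints for odd sets of size $s>1/\varepsilon$. For an odd set of size $s\le1/\varepsilon$, the mass of $x''$ inside it is at most
$$\frac{s-1}2+\varepsilon^3\binom s2\le(1+\varepsilon)\frac{s-1}2.$$
Hence $\mathbb Ef(Q\cap R)\ge(1-O(\varepsilon))\mathrm{OPT}$. Rescaling $\varepsilon$ proves Theorem 3. ∎

## 7. Lower bounds: proof of Theorem 4

If feasible sets have at most $n$ items, then a set of degree $d$ has at most $dn$ items. In a hypergraph, it has at most $d$ edges at each vertex.

### (a) Large entries

Take a cubic expander on $n$ vertices. There is an absolute $\varepsilon_1>0$ such that deleting at most $\varepsilon_1n$ vertices leaves a component with at least $0.9n$ vertices. Put $\Delta=n2^n$. The items are the pairs $(v,i)$ of a vertex and a label $i\in\{1,\dots,\Delta\}$.

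One row per vertex allows it at most one label. Each edge $uv$ has two rows of capacity $\Delta+1$. In these rows, $(u,i)$ has entries $(i,\Delta+1-i)$ and $(v,i)$ has entries $(\Delta+1-i,i)$. Each column has seven nonzero entries. The feasible sets are the partial labelings in which adjacent labeled vertices agree.

With probability at least $1-\exp(-n)$, some label is active at every vertex. So $\mathrm{OPT}\ge(1-\exp(-n))n$.

A feasible set with more than $(1-\varepsilon_1)n$ items uses one label at least $0.9n$ times. If $Q$ has degree $d$, at most $2d$ labels occur that often in $Q$. By Hoeffding's inequality, each has $0.9n$ or more active items with probability at most $\exp(-0.32n)$. Hence
$$\mathbb Ef(Q\cap R)\le\big(1-\varepsilon_1+2d\exp(-0.32n)\big)n.$$
For $\varepsilon=\varepsilon_1/2$ and large $n$, this forces $d=\Omega(\exp(0.32n))$, so $d\ge\Delta^{0.4}$.

### (b) Two constraints

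Take many blocks of $m$ items, and assign each item an integer $a_e$. The first $m-1$ items of each block get powers of two, all distinct across the instance. The last item gets minus their sum. The zero-sum sets are exactly the unions of blocks.

With $H=\max_e|a_e|$, give item $e$ the column $(H+a_e,H-a_e)$, and use capacities $(mH,mH)$. Feasible sets have at most $m$ items, and those with exactly $m$ items are the blocks.

With enough blocks, $\mathrm{OPT}\ge m-1/3$. A set $Q$ of degree $d$ contains at most $d$ blocks, so $\mathbb Ef(Q\cap R)\le m-1+dp^m$. For $\varepsilon=1/(3m)$ this forces $dp^m\ge1/3$.

### (c) Large edges

Take all $k$-subsets of a $2k$-set. They form $N=\frac12\binom{2k}k$ complementary pairs. With $p=2/\sqrt N$ we have $\mathrm{OPT}\ge2(1-\exp(-4))>1.96$.

A set of degree $d$ contains at most $d$ such pairs, so its value is at most $1+dp^2$. For $\varepsilon=1/4$ this forces $d\ge0.47/p^2=2^{\Omega(k)}/p$.

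### (d) Arbitrary weights

In this construction a few heavy random edges decide which of exponentially many matchings is useful. The matchings are a simple version of those in [F+]. Put $q=2n+1$.

*A digraph.* For each $x\in\mathbb Z_q^n$, make a left and a right *gadget*. Each gadget has nodes $(i,a)$ for $0\le i\le n$ and $a\in\mathbb Z_q$. For $i\ge1$ and $b=\pm1$ it has an arc $(i-1,a)\to(i,a+bx_i)$ labeled $(i,b)$. Every gadget starts at $(0,0)$. Left gadgets end at $(n,0)$ and right gadgets end at $(n,n)$.

For each $x$ and each $s'\in\{\pm1\}^n$, add a *bridge* of direction $s'$ from the end of left gadget $x$ to the start of right gadget $x+s'$. The *sources* are the starts of left gadgets. The *sinks* are the ends of right gadgets.

In *state* $s\in\{\pm1\}^n$, an arc labeled $(i,b)$ is *false* if $b\ne s_i$. A source–sink path with no false arc must satisfy $\langle s,x\rangle\equiv0$ and $\langle s,x+s'\rangle\equiv n\pmod q$. So its bridge has direction $s'=s$. Conversely, there are $q^{n-1}$ disjoint paths with no false arc.

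*Paths as matchings.* Split each node $v$ into $v^-$ and $v^+$, joined by an edge. Sources keep only $v^+$ and sinks keep only $v^-$. Let $N_0$ be the number of these split edges. An arc $u\to v$ becomes the edge $\{u^+,v^-\}$. All these edges have weight $1$.

Any $t$ disjoint source–sink paths give a matching of size $N_0+t$. Conversely, a matching of size $N_0+t$ contains the arcs of $t$ disjoint source–sink paths, as its symmetric difference with the split edges shows. Finally, add a private third vertex, its *port*, to the edge of each labeled arc.

*Enforcing the state.* For each $i$ there are $\Lambda=4q^{n+1}$ arcs labeled $(i,\pm1)$. Take a rooted tree of depth $O(\log\Lambda)$, with at most two children per node, that has one leaf for each of these arcs. Put the leaves for $(i,-1)$ at even depth and those for $(i,+1)$ at odd depth. The *value* of a tree edge is the number of leaves below it.

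Make each tree edge a vertex of the hypergraph. Make each tree node a hyperedge consisting of its incident tree edges and, for a leaf, the port of its arc. Its weight is the total value of its incident tree edges, plus $\Lambda$ for the root. All hyperedges have size at most $3$.

The $n$ roots are active with probability $1/2$, and every other edge is always active. Put $s_i=+1$ if root $i$ is active, and $s_i=-1$ otherwise.

The *standard choice* in tree $i$ takes the nodes of even depth if $s_i=+1$, and those of odd depth otherwise. It covers every tree edge and occupies exactly the ports of the false arcs.

Any active matching in the tree that leaves $u$ of these ports free weighs at least $u$ less than the standard choice. If it omits an active root, it loses $\Lambda\ge u$. Otherwise it agrees with the standard choice at the root. Membership alternates along covered tree edges, so each of the $u$ leaves lies below an uncovered tree edge. The uncovered edges therefore have total value at least $u$.

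*Conclusion.* Let $B(s)$ be $N_0$ plus the weight of the standard choices. Then $B(s)=O(n\Lambda\log\Lambda)=O(n^5q^{n-1})$, and $f(R)\ge B(s)+q^{n-1}$.

In any matching, a path with a false arc gains $1$ and costs at least $1$ in the trees. So $f(Q\cap R)$ is at most $B(s)$ plus the number of bridges of direction $s$ in $Q$. A set of degree $d$ contains at most $dq^n$ bridges. Hence
$$\mathbb Ef(Q\cap R)\le\mathbb EB(s)+dq^n/2^n.$$
Take $\varepsilon=c\,n^{-5}$ with a small absolute constant $c$, so that $(1-\varepsilon)\mathrm{OPT}\ge\mathbb EB(s)+q^{n-1}/2$. This forces $d\ge2^n/(2q)=2^{\Omega(\varepsilon^{-1/5})}$. ∎

To make every probability in (d) exactly $1/2$, replace each always-active edge by sufficiently many parallel copies.

## References

- [ABGR] A. Azarmehr, S. Behnezhad, A. Ghafari, R. Rubinfeld. Stochastic matching via in-n-out local computation algorithms. STOC 2025.
- [ALWZ] R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. Ann. of Math., 2021.
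- [B+] A. Blum, J. Dickerson, N. Haghtalab, A. Procaccia, T. Sandholm, A. Sharma. Ignorance is almost bliss: near-optimal stochastic matching with few queries. EC 2015.
- [BCDLST] A. Bernstein, J. Chen, A. Dudeja, Z. Langley, A. Sidford, T.-W. Tu. Matching composition and efficient weight reduction in dynamic matching. SODA 2025.
- [BD] S. Behnezhad, M. Derakhshan. Stochastic weighted matching: (1−ε) approximation. FOCS 2020.
- [BDH] S. Behnezhad, M. Derakhshan, M. Hajiaghayi. Stochastic matching with few queries: (1−ε) approximation. STOC 2020.
- [Beh] S. Behnezhad. Stochastic matching with polynomial degree. arXiv:2611.03367, 2026.
- [BFHR] S. Behnezhad, A. Farhadi, M. Hajiaghayi, N. Reyhani. Stochastic matching with few queries: new algorithms and tools. SODA 2019.
- [BK] J. van den Berg, H. Kesten. Inequalities with applications to percolation and reliability. J. Appl. Probab., 1985.
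- [Bol] B. Bollobás. On generalized graphs. Acta Math. Acad. Sci. Hungar., 1965.
- [DKL] S. Dughmi, Y. H. Kalayci, X. Liu. Near-optimal sparsifiers for stochastic knapsack and assignment problems. arXiv:2512.01240, 2025.
- [DKP] S. Dughmi, Y. H. Kalayci, N. Patel. On sparsification of stochastic packing problems. ICALP 2023.
- [DS] M. Derakhshan, M. Saneian. Query efficient weighted stochastic matching. ICALP 2025.
- [Edm] J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. J. Res. Nat. Bur. Standards, 1965.
- [F+] E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, A. Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.
- [FGH] A. Farhadi, J. Gilbert, M. Hajiaghayi. Generalized stochastic matching. AAAI 2022.
- [FKNP] K. Frankston, J. Kahn, B. Narayanan, J. Park. Thresholds versus fractional expectation-thresholds. Ann. of Math., 2021.
- [Für] Z. Füredi. Geometrical solution of an intersection problem for two hypergraphs. European J. Combin., 1984.
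- [GLS] M. Grötschel, L. Lovász, A. Schrijver. Geometric Algorithms and Combinatorial Optimization. Springer, 1988.
- [GP] M. Gupta, R. Peng. Fully dynamic (1+ε)-approximate matchings. FOCS 2013.
- [Lov] L. Lovász. Flats in matroids and geometric graphs. In Combinatorial Surveys, 1977.
- [Mar] K. Marton. A measure concentration inequality for contracting Markov chains. Geom. Funct. Anal., 1996.
- [Mon] A. Montanari. Estimating random variables from random sparse observations. European Trans. Telecomm., 2008.
- [MY] T. Maehara, Y. Yamaguchi. Stochastic packing integer programs with few queries. SODA 2018; arXiv:1707.04020.
- [PP] J. Park, H. T. Pham. A proof of the Kahn–Kalai conjecture. J. Amer. Math. Soc., 2024.
- [RT] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
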